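\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\finishproof}{\hfill $\Box$ \vspace{5mm}}
\newcommand{\p}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\gs}{{\mathsf g}}
\newcommand{\fs}{{\mathsf f}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Liouville's theorem for geodesic flows on ${\rm Diff}(\T)$}
\author{Claude}
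\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider right-invariant Sobolev metrics of order $s\ge1$ on the diffeomorphism group of the circle, with initial velocities distributed according to the Gibbs measure. For $s=3/2$ we prove that almost every initial velocity generates a {\em unique} global geodesic and that the resulting flow preserves the measure. For every other order the Galerkin approximations diverge. For the Weil--Petersson metric we show that our flow is the large genus limit of the geodesic flows on the moduli spaces of Riemann surfaces.
\end{abstract}

\section{Introduction}
The geodesic flow of a finite dimensional Riemannian manifold preserves the Liouville measure, and most of what is known about typical geodesics rests on this fact. We ask what remains of it on infinite dimensional Lie groups, whose geodesics describe the motion of fluids \cite{Arn}, \cite{EM}. We work with the group $\D={\rm Diff}(\T)$ of smooth orientation preserving diffeomorphisms of $\T=\R/2\pi\Z$. Kappeler, Loubet and Topalov \cite{KLT} proved that the exponential map of a Sobolev metric of integer order $k\ge1$ is an analytic chart of $\D$. The natural invariant measure, however, is a Gaussian measure for which the smooth vector fields, and even those of finite energy, form a null set. It turns out that there is one order, namely $3/2$, at which the exponential map nevertheless exists almost everywhere and Liouville's theorem holds -- see Theorems~\ref{Th:main} and~\ref{Th:other}.

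\medskip

Let $s\ge1$. By a {\em Sobolev metric of order $s$} we mean the right-invariant metric on $\D$ given at the identity by
\[
\langle u,v\rangle_A:=\frac1{2\pi}\int_\T (Au)\,v\,dx=\sum_{n\in\Z}a(n)\hat u(n)\overline{\hat v(n)},
\]
where the symbol $a$ of $A$ is a smooth, even, positive function on $\R$ with
\begin{equation}\label{e:symbol}
\big|\p_\xi^\mu\big(a(\xi)-|\xi|^{2s}\big)\big|\le C_\mu|\xi|^{2s-2-\mu}\qquad(|\xi|\ge1,\ \mu\ge0).
\end{equation}
Examples are $A=(1-\p_x^2)^s$ and the operators $\sum_{j=0}^k(-1)^j\p_x^{2j}$ of \cite{KLT}. We also admit, as a metric of order $3/2$, the {\em Weil--Petersson metric} on the quotient of $\D$ by the M\"obius group. Its symbol $a(n)=|n|^3-|n|$ vanishes on $Z:=\{0,\pm1\}$, and its velocities are normalized by $\hat u|_Z=0$. For the other metrics put $Z:=\emptyset$. Let $\alpha(n):=1/a(n)$ for $n\notin Z$ and $\alpha(n):=0$ for $n\in Z$.

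The geodesic equations are
\begin{equation}\label{e:geo}
\dot\varphi=u\circ\varphi,\quad\varphi(0)=\id,\qquad\qquad A\dot u+uAu'+2u'Au=0 .
\end{equation}
For $A=1-\p_x^2$ the last one is the Camassa--Holm equation, and for the Weil--Petersson metric it is called the Euler--Weil--Petersson equation. We write it as
\begin{equation}\label{e:euler}
\dot u=B(u,u),\qquad B(u,v):=\sum_{p,q\in\Z}\beta(p,q)\,\hat u(p)\hat v(q)\,e^{\ii(p+q)x},
\end{equation}
where
\[
\beta(p,q):=-\tfrac\ii2\,\alpha(p+q)\big[(q+2p)a(q)+(p+2q)a(p)\big].
\]
(In the Weil--Petersson case the bracket equals ${\rm sgn}(q)(q-p)(n^3-n)$, $n=p+q$, when $pq<0$. Hence the modes in $Z$ impose no further condition.) With $[u,w]:=uw'-u'w$, smooth velocities satisfy
\begin{equation}\label{e:arnold}
\langle B(u,u),w\rangle_A=\langle u,[u,w]\rangle_A\qquad\mbox{whenever}\quad\hat w|_Z=0 .
\end{equation}

The {\em Gibbs measure} $\gamma$, formally proportional to $\exp(-\frac12\|u\|_A^2)\,du$, is the law of
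\begin{equation}\label{e:gibbs}
u=\sum_{n\in\Z}\alpha(n)^{1/2}\eta_ne^{\ii nx},\qquad \eta_{-n}=\bar\eta_n,
\end{equation}
where $\eta_0$ is a standard real Gaussian, $\eta_1,\eta_2,\dots$ are standard complex Gaussians, and all of them are independent. Let $P_N$ be the projection onto the modes $|n|\le N$, $n\notin Z$. The {\em Galerkin approximation} $u^N$ is the solution of
\begin{equation}\label{e:galerkin}
\dot u^N=P_NB(u^N,u^N),\qquad u^N(0)=P_Nu_0 .
\end{equation}
It is global and its flow preserves the law of $P_Nu_0$ under $\gamma$ (Lemma~\ref{Lem:galerkin}).

Now let $s=3/2$. Then $\gamma$-almost every $u_0$ has infinite energy, and $u_0'$ is a logarithmically correlated Gaussian field, not a function. But $u_0$ lies in the Banach space $X$ of continuous functions satisfying, for some $K$ and all $0<h\le1/2$,
\[
|u(x+h)-u(x)|\le Kh\log\tfrac1h,\qquad|u(x+h)+u(x-h)-2u(x)|\le Kh\sqrt{\log\tfrac1h}\,.
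\]
We will see that $B$ extends to a bounded bilinear map $H^{1/2}\times H^{1/2}\to H^{-2}$.

\begin{Def}\label{Def:solution}
Let $s=3/2$ and let $I\ni0$ be an interval. A solution of \eqref{e:euler} on $I$ is a function $u\in C(I,H^{-2})\cap L^2_\loc(I,X)$ such that $u(t)=u(0)+\int_0^tB(u,u)\,dt'$ for all $t\in I$.
\end{Def}

A solution is log-Lipschitz in $x$, so it has a unique flow $\varphi(t)$, consisting of H\"older homeomorphisms of $\T$. We call $\varphi$ the {\em geodesic} with velocity $u$.

\begin{Th}\label{Th:main}
Consider a Sobolev metric of order $3/2$ or the Weil--Petersson metric. Two solutions of \eqref{e:euler} with the same initial value coincide. Moreover, there is a Borel set $\mathcal G\subseteq C(\T)$ with $\gamma(\mathcal G)=1$ such that the following hold.
\begin{itemize}
\item[(i)] Every $u_0\in\mathcal G$ is the initial value of a solution $t\mapsto\Phi_t(u_0)$ on $\R$, and hence of a unique geodesic $\varphi(t;u_0)$, $t\in\R$.
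\item[(ii)] $(\Phi_t)_{t\in\R}$ is a one-parameter group of Borel bijections of $\mathcal G$ which preserves $\gamma$.
\item[(iii)] As $N\to\infty$, $u^N$ converges to $t\mapsto\Phi_t(u_0)$ in $C(\R,H^{-2})$ and the flow of $u^N$ converges locally uniformly to $\varphi(\cdot\,;u_0)$, both in $\gamma$-probability.
\end{itemize}
\end{Th}

In particular, the Riemannian exponential map extends to a map
\[
{\rm Exp}:\mathcal G\to{\rm Homeo}(\T),\qquad u_0\mapsto\varphi(1;u_0),
\]
defined $\gamma$-almost everywhere. The next result shows that the order cannot be changed. It applies to all the metrics of \cite{KLT}, and so to the Camassa--Holm equation.

\begin{Th}\label{Th:other}
Consider a Sobolev metric of order $s\ge1$, $s\ne3/2$, and let $u_0$ have law $\gamma$. Then no subsequence of the processes $t\mapsto\widehat{u^N}(t,1)$ converges in law in $C([0,1],\C)$.
\end{Th}

Our third result identifies the flow of Theorem~\ref{Th:main} as a limit of finite dimensional geodesic flows. Choose a closed hyperbolic surface of genus $\gs$ at random with respect to the Weil--Petersson volume. Choose a standard Gaussian tangent vector to moduli space at this surface, and follow the Weil--Petersson geodesic which it generates. Uniformizing at a random unit tangent vector of the surface, one obtains a curve of Fuchsian groups $\Gamma_t$, and homeomorphisms $\varphi^\gs(t)$ of $\T$ conjugating $\Gamma_0$ to $\Gamma_t$. Let $u^\gs$ be the velocity of $\varphi^\gs$. The precise construction and normalization are given in section~\ref{Sec:genus}.

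\begin{Th}\label{Th:genus}
Consider the Weil--Petersson metric and let $u_0$ have law $\gamma$. As $\gs\to\infty$, the pair $(u^\gs,\varphi^\gs)$ converges in law to $\big(\Phi_\cdot(u_0),\varphi(\cdot\,;u_0)\big)$ in $C(\R,H^{-2})\times C(\R\times\T,\T)$.
\end{Th}

\medskip

{\it Related work:} The exponential map on smooth vector fields was studied in \cite{CK}, \cite{KLT} and, for fractional orders, in \cite{EK}. At order $3/2$, global existence for data in $H^r$, $r>3/2$, is due to Preston and Washabaugh \cite{PW} and to Bauer, Kolev and Preston \cite{BKP}. Gay-Balmaz and Ratiu \cite{GR}, building on \cite{NV} and \cite{TT}, constructed global Weil--Petersson geodesics for data in $H^{3/2}$. These results depend on the finiteness of the energy and so concern a $\gamma$-null set. The Gaussian field \eqref{e:gibbs} of the Weil--Petersson metric is the one driving Malliavin's canonical diffusion \cite{Mal}; for the modulus of continuity of that diffusion see \cite{AR}.

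Invariant Gibbs measures for semilinear equations go back to \cite{LRS} and \cite{Bou}; see also \cite{DNY}. Equation \eqref{e:euler} is quasilinear and has no dispersion. The closest results are those of Albeverio and Cruzeiro \cite{AC} and Flandoli \cite{Fla} on the two dimensional Euler equation with white noise vorticity, where stationary solutions are obtained by compactness, without uniqueness. We know of no earlier construction of a unique flow preserving the Gibbs measure of a right-invariant metric on $\D$, nor of a large genus limit of the Weil--Petersson flow. For that flow in fixed genus see \cite{Wol} and \cite{BMW}.

\medskip

{\it Method:} The main point is the deterministic uniqueness statement. The classical argument of Yudovich \cite{Yud} is not available, since $u'$ is not a function, and neither is the method of \cite{EM} and \cite{KLT}, since we have no Lipschitz bound on the geodesic. We compare two geodesics only on scales larger than a small, growing length $\rho(t)$, in the spirit of the estimates with loss of regularity in \cite{BC}. A cancellation in $\beta$, special to the order $3/2$, implies that the difference of the accelerations costs exactly two powers of $\log(1/\rho)$. This is what a second order equation can afford. The estimates use Bony's decomposition \cite{Bon}. The passage from uniqueness to Theorem~\ref{Th:main} follows known lines: invariance provides the a priori bounds, as in \cite{Lan} and \cite{AC}, and uniqueness improves convergence in law to convergence in probability, as in \cite{GK}.

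\medskip

{\it Organization of the paper:} Section~\ref{Sec:F} contains the estimates for the acceleration, and section~\ref{Sec:unique} the proof of uniqueness. Theorems~\ref{Th:main}, \ref{Th:other} and~\ref{Th:genus} are proved in sections~\ref{Sec:gibbs}, \ref{Sec:other} and~\ref{Sec:genus} respectively. A lemma on bilinear multipliers is deferred to Appendix~\ref{App}.

\medskip

{\it Smooth approximations:} The flow $\Phi_t$ is the limit of the Galerkin flows and, for the Weil--Petersson metric, of the geodesic flows on moduli spaces. We do not prove that the smooth solutions of the untruncated equation \eqref{e:euler} with data $P_Nu_0$ converge to it, because we have no invariant measure with which to control them. Likewise, Theorem~\ref{Th:other} concerns the Galerkin scheme only.

\medskip

{\it Notation:} Functions on $\T$ are identified with $2\pi$-periodic functions on $\R$, and homeomorphisms with their lifts. Dots and primes denote derivatives in $t$ and $x$. We write $\|u\|_\Lip:=\|u\|_\infty+\|u'\|_\infty$, $\langle\xi\rangle:=1+|\xi|$ and $\delta_h^2u(x):=u(x+h)+u(x-h)-2u(x)$. The spectrum of $u$ is the support of $\hat u$. Spaces of continuous functions of $t\in\R$ carry the topology of locally uniform convergence. Unless stated otherwise, the constants $C,c>0$ depend only on $a$ and on the exponents involved.

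\section{The acceleration $F$}\label{Sec:F}
In sections~\ref{Sec:F}--\ref{Sec:gibbs} we assume $s=3/2$. We regard $a$ and $\alpha$ as smooth even functions on $\R$ such that \eqref{e:symbol} holds and $\alpha(\xi)=1/a(\xi)$ for $|\xi|\ge2$. No condition is imposed on the modes in $Z$ in this section and the next. Put
\[
F(u,v):=B(u,v)+\tfrac12(uv)',\qquad F(u):=F(u,u),
\]
so that \eqref{e:euler} reads $\dot u+uu'=F(u)$, and formally $\ddot\varphi=F(u)\circ\varphi$. The symbol of $F$ is the symmetric function $\fs(p,q):=\beta(p,q)+\frac\ii2(p+q)$. With
\[
E(n,q):=(2n-q)a(q)+(n+q)a(q-n)
\]
one has the two identities
\begin{subequations}
\begin{align}
\fs(p,q)&=\tfrac\ii2\big[n-\alpha(n)E(n,q)\big],\qquad n=p+q,\label{e:f1}\\
\fs(p,q)-\ii p&=\tfrac\ii2\,\alpha(p+q)\big[E(-p,q)-(p+2q)a(p)\big],\qquad|p+q|\ge2 .\label{e:f2}
\end{align}
\end{subequations}
The following lemma is the cancellation mentioned in the introduction.

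\begin{Lemma}\label{Lem:E}
For $|q|\ge4$ and $|n|\le|q|/8$ one has $|\p_n^\mu\p_q^\nu E|\le C_{\mu\nu}\langle n\rangle^{3-\mu}|q|^{1-\nu}$.
\end{Lemma}
{\it Proof.} Write $a=|\xi|^3+b$. Since $(2n-q)q^3+(n+q)(q-n)^3=n^3(2q-n)$,
\[
E(n,q)={\rm sgn}(q)\,n^3(2q-n)+n\Big[2b(q)+b(q-n)-q\int_0^1b'(q-\theta n)\,d\theta\Big].
\]
By \eqref{e:symbol}, the derivatives of order $\mu+\nu$ of the bracket are $O(|q|^{1-\mu-\nu})$. \finishproof

Suppose that $|p|\le|q|$. If $n=p+q$ is in the range of Lemma~\ref{Lem:E}, then $|\beta(p,q)|\le C\langle q\rangle$. Otherwise $\langle q\rangle\le C\langle n\rangle$, and the same bound is obvious. Hence $|\beta(p,q)|^2\le C\langle p\rangle\langle q\rangle\langle p+q\rangle$ for all $p,q$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:Bbound}
\|B(u,v)\|_{H^{-2}}\le C\|u\|_{H^{1/2}}\|v\|_{H^{1/2}} .
\end{equation}

Fix a smooth even function $\phi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $S_j$ be the Fourier multiplier with symbol $\phi(2^{-j}\xi)$ for $j\ge0$, and $S_j:=0$ for $j<0$. Let $\Delta_j:=S_j-S_{j-1}$, with symbol $\phi_j$, and $\tilde\Delta_j:=\sum_{|i-j|\le10}\Delta_i$. We use Bernstein's inequalities freely. We also use that, for $0<\sigma<1$, a series $\sum_ju_j$ has $C^\sigma$-norm at most $C\sup_j2^{j\sigma}\|u_j\|_\infty$ if the spectrum of $u_j$ lies in $c2^j\le\langle n\rangle\le C2^j$; see \cite[Chapter 2]{BCD}.

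Splitting $\fs\sum_{i,j}\phi_i(p)\phi_j(q)$ according to the size of $i-j$, we obtain
\begin{equation}\label{e:dec}
\begin{split}
F(u,v)=\sum_{j\ge0}\Big(T_j(u,v)+T_j(v,u)&+\sum_{i\le j-5}\big(R_{ij}(u,v)+R_{ij}(v,u)\big)\\
&+\sum_{l\le j+6}Q_{lj}(u,v)\Big).
\end{split}
\end{equation}
Here $T_j(u,v):=S_{j-5}u'\,\Delta_jv$, while $R_{ij}$ and $Q_{lj}$ have the symbols
\[
(\fs(p,q)-\ii p)\,\phi_i(p)\phi_j(q)\qquad\mbox{and}\qquad\fs(p,q)\,\phi_l(p+q)\,\phi_j(q)\sum_{|i-j|\le4}\phi_i(p).
\]
The spectra of $T_j(u,v)$ and $R_{ij}(u,v)$ lie in $2^{j-2}\le|n|\le2^{j+2}$, and that of $Q_{lj}(u,v)$ lies in the support of $\phi_l$.

By \eqref{e:f2} and Lemma~\ref{Lem:E}, the derivative $\p_p^\mu\p_q^\nu$ of the symbol of $R_{ij}$ is $O(2^{2i-j}2^{-i\mu-j\nu})$. By \eqref{e:f1} and Lemma~\ref{Lem:E}, the derivative $\p_n^\mu\p_q^\nu$ of the symbol of $Q_{lj}$, taken in the variables $(n,q)$, is $O(2^j2^{-l\mu-j\nu})$. Outside the range of the lemma, either $j$ is bounded or $|p|,|q|,|n|$ are comparable, and this last bound is immediate.

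For a bilinear operator $G$ put
\[
\Cc_G(\zeta;u,v):=\zeta\,G(u,v)'-G(\zeta u',v)-G(u,\zeta v').
\]
Lemma~\ref{Lem:kernel} now gives
\begin{equation}\label{e:pieces}
\|G(u,v)\|_\infty\le CM\|u\|_\infty\|v\|_\infty,\quad\|\Cc_G(\zeta;u,v)\|_\infty\le CM\|\zeta'\|_\infty\|u\|_\infty\|v\|_\infty,
\end{equation}
with $M=2^{2i-j}$ for $G=R_{ij}$ and $M=2^j$ for $G=Q_{lj}$. In the first inequality $(u,v)$ may be replaced on the right by $(\tilde\Delta_iu,\tilde\Delta_jv)$, respectively $(\tilde\Delta_ju,\tilde\Delta_jv)$. Finally, let
\[
\|v\|_*^2:=\|v\|_\Lip^2+\sum_{j\ge0}4^j\|\Delta_jv\|_\infty^2 .
\]

\begin{Prop}\label{Prop:F}
Let $u,v,\zeta\in C^\infty(\T)$ and $0<\sigma<1$. Then
\begin{itemize}
\item[(i)] $\|F(u,v)\|_{C^\sigma}\le C\|u\|_\Lip\|v\|_{C^\sigma}$;
\item[(ii)] $\|F(v)'\|_\infty\le C\|v\|_*^2$;
\item[(iii)] $\|\zeta F(v)'-2F(\zeta v',v)\|_{C^{1/2}}\le C\|\zeta\|_{C^{1/2}}\|v\|_*^2$.
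\end{itemize}
\end{Prop}
{\it Proof.} $(i)$ Let $\|u\|_\Lip=\|v\|_{C^\sigma}=1$. Then $\|\tilde\Delta_ju\|_\infty\le C2^{-j}$, $\|\tilde\Delta_jv\|_\infty\le C2^{-j\sigma}$ and $\|S_jv'\|_\infty\le C2^{j(1-\sigma)}$. Hence $T_j(u,v)$, $T_j(v,u)$, $\sum_iR_{ij}(u,v)$ and $\sum_iR_{ij}(v,u)$ are all $O(2^{-j\sigma})$, and $\sum_{j\ge l-6}Q_{lj}(u,v)$ is $O(2^{-l\sigma})$. The location of the spectra gives the claim.

\medskip

$(ii)$ Let $m_j:=2^j\|\tilde\Delta_jv\|_\infty$, so that $\sum m_j^2\le C\|v\|_*^2$. The functions $R_{ij}(v,v)'$ and $\Delta_iv''\Delta_jv$, $i\le j-5$, are $O(2^{i-j}m_im_j)$, and $Q_{lj}(v,v)'$ is $O(2^{l-j}m_j^2)$. The sums of these bounds are $O(\sum m_j^2)$. What remains of $F(v)'$ is
\[
2\sum_jS_{j-5}v'\,\Delta_jv'=(v')^2-\sum_{|i-j|\le4}\Delta_iv'\,\Delta_jv',
\]
which is also $O(\|v\|_*^2)$.

\medskip

$(iii)$ The function to be estimated is $\Cc_F(\zeta;v,v)$. Let $\|v\|_*=1$. It suffices to prove, for every $0<\sigma<1$, that
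\begin{equation}\label{e:claim}
\|\Cc_F(\zeta;v,v)\|_{C^\sigma}\le C2^{k\sigma}
\end{equation}
whenever $\|\zeta\|_\infty\le1$ and the spectrum of $\zeta$ lies in $|n|\le2^{k+1}$. Indeed, for a general $\zeta$, the cases $\sigma=1/4$ and $\sigma=3/4$ then give
\[
\|\Delta_l\Cc_F(\Delta_k\zeta;v,v)\|_\infty\le C2^{-l/2}2^{-|k-l|/4}\|\zeta\|_{C^{1/2}},
\]
and we can sum over $k$.

To prove \eqref{e:claim}, let $v_0:=S_{k+20}v$. By $(ii)$, $\zeta F(v_0)'$ is $O(1)$, and its spectrum lies in $|n|\le C2^k$. Thus its $C^\sigma$-norm is $O(2^{k\sigma})$. By $(i)$, the same is true of $F(\zeta v_0',v_0)$. So \eqref{e:claim} holds for $v_0$.

The rest is $\Cc_F(\zeta;v+v_0,v-v_0)$. Neither $v-v_0$ nor $\zeta(v-v_0)'$ has spectrum in $|n|\le2^{k+19}$, so only the terms of \eqref{e:dec} with $j\ge k+10$ contribute. Fix such a $j$, and let $u,w$ be any functions with $\|u\|_\Lip,\|w\|_\Lip\le1$. We will show that
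\begin{equation}\label{e:claim2}
\|\Cc_{T_j}\|_{C^\sigma}+\sum_i\|\Cc_{R_{ij}}\|_{C^\sigma}+\sum_l\|\Cc_{Q_{lj}}\|_{C^\sigma}\le C2^{j\sigma}2^{k-j},
\end{equation}
all commutators being evaluated at $(\zeta;u,w)$. Summing over $j\ge k+10$ then proves \eqref{e:claim}. Note that $\|\zeta'\|_\infty\le C2^k$, and that all these commutators have spectrum in $|n|\le C2^j$.

First,
\[
\Cc_{T_j}=\big(\zeta S_{j-5}u''-S_{j-5}(\zeta u')'\big)\Delta_jw+S_{j-5}u'\big(\zeta\Delta_jw'-\Delta_j(\zeta w')\big).
\]
Let $\kappa$ be the convolution kernel of $S_{j-5}$. The first bracket equals $\int\kappa'(y)(\zeta(x)-\zeta(x-y))u'(x-y)\,dy$, which is $O(2^k)$. In the same way the second bracket is $O(2^{k-j})$. Hence $\Cc_{T_j}=O(2^{k-j})$.

Next consider $R_{ij}$. If $i\ge k+10$, then $\Cc_{R_{ij}}$ is unchanged when $(u,w)$ is replaced by $(\tilde\Delta_iu,\tilde\Delta_jw)$, and the second inequality in \eqref{e:pieces} bounds it by $C2^{k-j}2^{i-j}$. If $i<k+10$, the first inequality in \eqref{e:pieces} bounds each of the three terms of $\Cc_{R_{ij}}$ by $C2^{i-j}$. Hence $\sum_i\|\Cc_{R_{ij}}\|_\infty\le C2^{k-j}$.

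Finally, in $\Cc_{Q_{lj}}$ we may replace $(u,w)$ by $(\tilde\Delta_ju,\tilde\Delta_jw)$, so $\Cc_{Q_{lj}}=O(2^{k-j})$. For $l\ge k$ its spectrum lies in $|n|\le C2^l$, and therefore
\begin{equation}\label{e:Ql}
\|\Cc_{Q_{lj}}\|_{C^\sigma}\le C2^{l\sigma}2^{k-j}.
\end{equation}
For $l<k$, the term $\zeta Q_{lj}(u,w)'$ is $O(2^{l-j})$ and has spectrum in $|n|\le C2^k$. The sum of the other two terms is therefore $O(2^{k-j})$, and it has spectrum in $|n|\le C2^l$. Since $2^{k\sigma}2^l\le2^{l\sigma}2^k$, \eqref{e:Ql} holds again. Summing over $l\le j+6$ completes the proof of \eqref{e:claim2}. \finishproof

\section{Uniqueness of geodesics}\label{Sec:unique}
By the usual description of moduli of continuity in terms of dyadic blocks, the norm of $X$ can be taken to be
\[
\|u\|_X:=\sup_{j\ge0}\frac{\|S_ju\|_\Lip}{1+j}+\sup_{j\ge0}\frac{2^j\|\Delta_ju\|_\infty}{(1+j)^{1/2}} .
\]
Note that $X\subseteq H^r$ for all $r<1$.

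\begin{Lemma}\label{Lem:trunc}
Let $\|u\|_X\le K$, $0<\rho\le1/4$ and $\Lambda\ge\log(1/\rho)$. Let $J$ be the integer with $2^{-J}\le\rho<2^{1-J}$, and let $v:=S_Ju$. Then
\begin{gather*}
\|u-v\|_\infty\le CK\Lambda\rho,\qquad\|v\|_*\le CK\Lambda,\qquad\|v''\|_\infty\le CK\Lambda/\rho,\\
\|\delta_h^2v\|_\infty\le CK\Lambda^{1/2}|h|,\qquad\|F(u)-F(v)\|_{C^{1/2}}\le CK^2\Lambda^2\rho^{1/2}.
\end{gather*}
In particular, $\|F(u)\|_{C^{1/2}}\le CK^2$ and
\begin{equation}\label{e:LL}
|u(x)-u(y)|\le CK\Lambda\,(\rho+|x-y|).
\end{equation}
\end{Lemma}
{\it Proof.} Since $1+J\le C\Lambda$, the first three bounds follow from the definition of the norm. The fourth follows from $\|\delta_h^2\Delta_jv\|_\infty\le C\min(1,4^jh^2)\|\Delta_jv\|_\infty$. By \eqref{e:Bbound}, $F(S_ju)\to F(u)$ in $H^{-2}$. Hence
\[
F(u)-F(v)=\sum_{j>J}F(S_ju+S_{j-1}u,\Delta_ju).
\]
By Proposition~\ref{Prop:F} $(i)$, the $j$-th term has $C^{1/2}$-norm at most $CK^2j^{3/2}2^{-j/2}$. \finishproof

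Taking $\rho=|x-y|$ in \eqref{e:LL}, we see that $u$ is log-Lipschitz. By Osgood's lemma, a vector field $u\in L^1_\loc(I,X)$ has a unique flow $\varphi(t)$ with $\varphi(0)=\id$, and it consists of H\"older homeomorphisms \cite[Chapter 3]{BCD}. The same lemma shows that if $u^k\in L^1_\loc(I,X)$ and $u^k\to u$ in $L^1_\loc(I,L^\infty)$, then the flows of $u^k$ converge locally uniformly to that of $u$.

\begin{Lemma}\label{Lem:lagrange}
Let $u$ be a solution of \eqref{e:euler} on $I$ with flow $\varphi$. Then $u$ is continuous on $I\times\T$, and for all $t\in I$
\[
u(t)\circ\varphi(t)=u(0)+\int_0^tF(u(t'))\circ\varphi(t')\,dt' .
\]
\end{Lemma}
{\it Proof.} The function $S_ju$ is smooth in $x$ and absolutely continuous in $t$, and
\[
\frac d{dt}\big[(S_ju)\circ\varphi\big]=\big(S_jF(u)+r_j\big)\circ\varphi,\qquad r_j:=u\,S_ju'-\tfrac12S_j(u^2)' .
\]
If $\kappa_j$ is the kernel of $S_j$, then $r_j(x)=-\frac12\int\kappa_j'(y)(u(x-y)-u(x))^2dy$. By \eqref{e:LL}, $\|r_j\|_\infty\le C(1+j)^22^{-j}\|u\|_X^2$. So the right hand side converges to $F(u)\circ\varphi$ in $L^1_\loc(I,L^\infty)$. At any time at which $u\in X$, we have $S_ju\to u$ uniformly. Integrating from such a time, we find that $(S_ju)\circ\varphi$ converges locally uniformly on $I\times\T$. As $(t,x)\mapsto(t,\varphi(t,x))$ is a homeomorphism, so does $S_ju$. Both statements follow. \finishproof

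For $0<\rho\le1/4$ and $f\in C(\T)$ define
\[
\|f\|_\rho:=\max\Big\{\frac{\|f\|_\infty}{\sqrt\rho},\ \sup_{x,y\in\R}\frac{|f(x)-f(y)|}{\sqrt{\rho\,(\rho+|x-y|)}}\Big\}.
\]
This is a H\"older norm which ignores the scales below $\rho$. One checks directly that
\begin{subequations}
\begin{gather}
\|f\|_\rho\le2\rho^{-1}\|f\|_\infty,\qquad\|f\|_\rho\le C\rho^{-1/2}\|f\|_{C^{1/2}},\label{e:n1}\\
\|f\|_{C^{1/2}}\le C\rho^{1/2}\big(\|f\|_\rho+\|f'\|_\infty\big),\label{e:n2}\\
\|f\circ(\id+\xi)\|_\rho\le2\|f\|_\rho\qquad\mbox{if}\quad\|\xi\|_\rho\le1 .\label{e:n3}
\end{gather}
\end{subequations}

\begin{Prop}\label{Prop:stab}
There are constants $0<c_0\le1$ and $C_0$ with the following property. Let $0<\rho\le1/4$, $\Lambda\ge\log(1/\rho)$, $K\ge1$ and $\|u\|_X,\|\tilde u\|_X\le K$. Let $\psi=\id+\xi$ with $\xi\in C(\T)$, and assume that
\[
\|\xi\|_\rho\le c_0,\qquad\|\tilde u\circ\psi-u\|_\rho\le\Lambda .
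\]
Then $\|F(\tilde u)\circ\psi-F(u)\|_\rho\le C_0K^2\Lambda^2$.
\end{Prop}

We first show how this implies uniqueness.

\begin{Th}\label{Th:unique}
If $u$ and $\tilde u$ are solutions of \eqref{e:euler} on $I$ and $u(0)=\tilde u(0)$, then $u=\tilde u$.
\end{Th}
{\it Proof.} The equation is invariant under translations in time and under $u(t)\mapsto-u(-t)$. So it suffices to prove that $u=\tilde u$ on some interval $[0,T]$ with $T>0$. Let $\varphi,\tilde\varphi$ be the two flows, and put
\[
\psi:=\tilde\varphi\circ\varphi^{-1},\quad\xi:=\psi-\id,\quad w:=\tilde u\circ\psi-u,\quad G:=F(\tilde u)\circ\psi-F(u).
\]
Then $\xi(0)=w(0)=0$ and, by Lemma~\ref{Lem:lagrange},
\begin{equation}\label{e:ode}
(\xi\circ\varphi)^\cdot=w\circ\varphi,\qquad(w\circ\varphi)^\cdot=G\circ\varphi .
\end{equation}
Let $K(t):=1+\|u(t)\|_X+\|\tilde u(t)\|_X$, and let $L$ be a large constant, to be fixed below. Choose $T>0$ with $L\int_0^TK^2dt\le1/2$. For $\Lambda\ge3$ put
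\[
\rho(t):=\exp\Big(-\Lambda+L\Lambda\int_0^tK^2dt'\Big)\in\big[e^{-\Lambda},e^{-\Lambda/2}\big].
\]
The function
\[
d(t):=\max\big\{\|\xi(t)\|_{\rho(t)}/c_0,\ \|w(t)\|_{\rho(t)}/\Lambda\big\}
\]
is continuous on $[0,T]$ and vanishes at $0$. We claim that if $d\le1$ on $[0,t_1]$, then $d(t_1)\le1/2$.

Fix $x,y\in\R$, and put $r(t):=|\varphi(t,x)-\varphi(t,y)|$ and $\omega:=\sqrt{\rho(\rho+r)}$. By \eqref{e:LL}, $|\dot r|\le CK\Lambda(\rho+r)$. Thus, if $L$ is large enough, almost everywhere
\[
\frac{\dot\omega}\omega=\frac{\dot\rho}{2\rho}+\frac{\dot\rho+\dot r}{2(\rho+r)}\ge\frac12LK^2\Lambda-CK\Lambda\ge\frac14LK^2\Lambda .
\]
Write $[f]:=|f(t,\varphi(t,x))-f(t,\varphi(t,y))|$. On $[0,t_1]$ we have $[w]\le\Lambda\omega$, and $[G]\le C_0K^2\Lambda^2\omega$ by Proposition~\ref{Prop:stab}. So \eqref{e:ode} gives
\[
[\xi](t_1)\le\int_0^{t_1}\Lambda\omega\,dt\le\frac4L\,\omega(t_1),\qquad[w](t_1)\le\int_0^{t_1}C_0K^2\Lambda^2\omega\,dt\le\frac{4C_0}L\,\Lambda\,\omega(t_1).
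\]
The same computation with $\sqrt\rho$ in place of $\omega$ bounds $\|\xi(t_1)\|_\infty$ and $\|w(t_1)\|_\infty$. If we also require $L\ge8\max(1/c_0,C_0)$, the claim follows.

By continuity, $d\le1$ on $[0,T]$. Hence $\|\xi\|_\infty+\|w\|_\infty\le2\Lambda e^{-\Lambda/4}$ on $[0,T]$. Since $T$ does not depend on $\Lambda$, we get $\xi=w=0$, that is, $u=\tilde u$. \finishproof

{\it Proof of Proposition~\ref{Prop:stab}.} Let $\zeta$ be the convolution of $\xi$ with a standard mollifier supported in $[-\rho,\rho]$. Then
\[
\|\xi-\zeta\|_\infty\le C\rho,\qquad\|\zeta\|_\rho\le c_0,\qquad\|\zeta'\|_\infty\le Cc_0,\qquad\|\zeta''\|_\infty\le C/\rho .
\]
Choose $c_0$ so that $\|\zeta'\|_\infty\le1/2$. By \eqref{e:n2}, $\|\zeta\|_{C^{1/2}}\le C\rho^{1/2}$. For $0\le\theta\le1$ the map $\chi_\theta:=\id+\theta\zeta$ is a smooth diffeomorphism with $1/2\le\chi_\theta'\le3/2$. So composition with $\chi_\theta^{\pm1}$ is uniformly bounded on $C^{1/2}$.

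With $J$ as in Lemma~\ref{Lem:trunc}, put $v:=S_Ju$, $\tilde v:=S_J\tilde u$, $v_\theta:=v\circ\chi_\theta^{-1}$ and $\chi:=\chi_1$. Then $F(\tilde u)\circ\psi-F(u)=G_1+G_2+G_3+G_4$, where
\begin{align*}
G_1&:=\big(F(\tilde u)-F(\tilde v)\big)\circ\psi+F(v)-F(u),&G_2&:=F(\tilde v)\circ\psi-F(\tilde v)\circ\chi,\\
G_3&:=\big(F(\tilde v)-F(v_1)\big)\circ\chi,&G_4&:=F(v_1)\circ\chi-F(v).
\end{align*}
We show that $\|G_m\|_\rho\le CK^2\Lambda^2$ for each $m$.

For $G_1$ this follows from Lemma~\ref{Lem:trunc}, \eqref{e:n1} and \eqref{e:n3}. For $G_2$ it follows from \eqref{e:n1}, since Proposition~\ref{Prop:F} $(ii)$ gives
\[
\|G_2\|_\infty\le C\|\tilde v\|_*^2\|\xi-\zeta\|_\infty\le CK^2\Lambda^2\rho .
\]

To treat $G_3$, let $w:=\tilde v\circ\chi-v$. By Lemma~\ref{Lem:trunc}, $w$ differs from $\tilde u\circ\psi-u$ by at most $CK\Lambda\rho$ in the supremum norm. Hence $\|w\|_\rho\le CK\Lambda$. Also $\|w'\|_\infty\le CK\Lambda$, so $\|w\|_{C^{1/2}}\le CK\Lambda\rho^{1/2}$ by \eqref{e:n2}. Now
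\[
F(\tilde v)-F(v_1)=F(\tilde v+v_1,w\circ\chi^{-1}),
\]
and Proposition~\ref{Prop:F} $(i)$ gives $\|G_3\|_{C^{1/2}}\le CK^2\Lambda^2\rho^{1/2}$.

To treat $G_4$, let $\zeta_\theta:=\zeta\circ\chi_\theta^{-1}$, so that $\|\zeta_\theta\|_{C^{1/2}}\le C\rho^{1/2}$. Differentiating $v_\theta\circ\chi_\theta=v$ gives $\p_\theta v_\theta=-\zeta_\theta v_\theta'$. Therefore
\[
G_4=\int_0^1\big(\zeta_\theta F(v_\theta)'-2F(\zeta_\theta v_\theta',v_\theta)\big)\circ\chi_\theta\,d\theta .
\]
By Proposition~\ref{Prop:F} $(iii)$ and \eqref{e:n1}, it remains to show that $\|v_\theta\|_*\le CK\Lambda$.

Clearly $\|v_\theta\|_\Lip\le CK\Lambda$ and $\|v_\theta''\|_\infty\le CK\Lambda/\rho$. Hence $2^j\|\Delta_jv_\theta\|_\infty\le CK\Lambda2^{J-j}$ for $j>J$. For the lower frequencies write $\chi_\theta^{-1}(x\pm h)=\chi_\theta^{-1}(x)\pm h_\pm$. Then $|h_\pm|\le2|h|$. Since $\chi_\theta^{-1}=\id-\theta\zeta_\theta$, also $|h_+-h_-|\le C(\rho|h|)^{1/2}$. So Lemma~\ref{Lem:trunc} gives
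\[
|\delta_h^2v_\theta(x)|\le\|\delta_{h_+}^2v\|_\infty+\|v'\|_\infty|h_+-h_-|\le CK\Lambda^{1/2}|h|+CK\Lambda(\rho|h|)^{1/2}.
\]
For $j\ge1$ the kernel of $\Delta_j$ is even and has mean zero. It follows that
\[
2^j\|\Delta_jv_\theta\|_\infty\le CK\big(\Lambda^{1/2}+\Lambda2^{(j-J)/2}\big),\qquad1\le j\le J .
\]
As $J\le C\Lambda$, the sum of the squares of all these bounds is at most $CK^2\Lambda^2$. \finishproof

\section{The Gibbs measure and the exponential map}\label{Sec:gibbs}
\begin{Lemma}\label{Lem:galerkin}
For any of our metrics, of any order, the system \eqref{e:galerkin} has a global flow which preserves $(P_N)_*\gamma$.
\end{Lemma}
{\it Proof.} By \eqref{e:arnold} with $w=u$, the energy $\|u\|_A^2$ is conserved. The divergence of the vector field is $2\hat u(0)\sum_n\beta(n,0)$, the sum running over $|n|\le N$, $n\notin Z$. It vanishes because $\beta(n,0)$ is odd in $n$. \finishproof

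\begin{Lemma}\label{Lem:gauss}
For $s=3/2$ one has $\int\|u\|_X^2\,d\gamma<\infty$.
\end{Lemma}
{\it Proof.} Since $\alpha(n)\le C\langle n\rangle^{-3}$, each of
\[
\frac{S_ju(x)}{1+j},\qquad\frac{S_ju'(x)}{1+j},\qquad\frac{2^j\Delta_ju(x)}{(1+j)^{1/2}}
\]
is a centered Gaussian of variance at most $C/(1+j)$. As a function of $x$, each is a trigonometric polynomial of degree at most $2^{j+1}$. By Bernstein's inequality, its supremum is at most twice its maximum over $C2^j$ equally spaced points. Thus, for large $\lambda$,
\[
\gamma(\|u\|_X>\lambda)\le C\sum_{j\ge0}2^je^{-c\lambda^2(1+j)}\le Ce^{-c\lambda^2}.
\]
\finishproof

Let $\mathcal S\subseteq C(\R,H^{-2})$ be the set of solutions on $\R$ whose modes in $Z$ vanish. It is a Borel set, because $\|\cdot\|_X$ is lower semicontinuous on $H^{-2}$ and $B(u,u)=\lim B(S_ju,S_ju)$ on $H^{1/2}$. The following proposition will be used both for the Galerkin approximations and for the moduli spaces.

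\begin{Prop}\label{Prop:limit}
Let $u^k$, $k\ge1$, be random elements of $C(\R,H^{-2})$ with paths in $L^2_\loc(\R,X)$. Assume that
\begin{itemize}
\item[{\rm(a)}] $\dot u^k=\Pi_kB(u^k,u^k)$, where either $\Pi_k=P_{N_k}$ with $N_k\to\infty$, or $\Pi_k={\rm Id}$;
\item[{\rm(b)}] the law of $u^k(t)$ does not depend on $t$, and $\E|\widehat{u^k}(t,n)|^2\le\alpha(n)$ for all $n$;
\item[{\rm(c)}] any finitely many Fourier coefficients of $u^k(0)$ converge jointly in law to those of \eqref{e:gibbs}.
\end{itemize}
Then the laws of $u^k$ are tight. If $u^k\to u$ almost surely in $C(\R,H^{-2})$, then $u\in\mathcal S$ almost surely, $u(t)$ has law $\gamma$ for every $t$, and the flows of $u^k$ converge locally uniformly, in probability, to the flow of $u$.
\end{Prop}
{\it Proof.} Since $\sum\langle n\rangle^{3/2}\alpha(n)<\infty$, (b) and (c) imply that $u^k(0)$ converges in law to $\gamma$ in $H^{3/4}$. By (b) and Fatou's lemma, $\E\|u^k(0)\|_{H^{3/4}}^2$ converges to the corresponding moment of $\gamma$. Hence the variables $m_k(t):=\|u^k(t)\|_{H^{3/4}}^2$, $k\ge1$, $t\in\R$, are uniformly integrable. By \eqref{e:Bbound}, for $t,t'\in[-T,T]$ and $\lambda>0$,
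\[
\|u^k(t)-u^k(t')\|_{H^{-2}}\le C\lambda|t-t'|+C\int_{-T}^Tm_k\,{\bf 1}_{\{m_k>\lambda\}}\,dt'' .
\]
The expectation of the last term tends to $0$ as $\lambda\to\infty$, uniformly in $k$. So the paths are equicontinuous in probability. Together with the tightness of $u^k(t)$ for each $t$, this gives tightness in $C(\R,H^{-2})$.

Now let $u^k\to u$ almost surely. Each $u(t)$ has law $\gamma$, so $u\in L^2_\loc(\R,X)$ almost surely, by Lemma~\ref{Lem:gauss} and Fubini's theorem. For fixed $t$ and $n$, $\widehat{u^k}(t,n)$ converges almost surely to $\hat u(t,n)$ and has no larger second moment. Hence it converges in mean square. By dominated convergence,
\[
\E\int_{-T}^T\|u^k-u\|_{H^{3/4}}^2\,dt\to0 .
\]
By \eqref{e:Bbound} we can pass to the limit in the integrated form of (a), so $u\in\mathcal S$. Since $H^{3/4}\subseteq L^\infty$, the flows converge by the remark preceding Lemma~\ref{Lem:lagrange}. \finishproof

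{\it Proof of Theorem~\ref{Th:main}.} Uniqueness is Theorem~\ref{Th:unique}. It says that the continuous map ${\rm ev}_0:\mathcal S\to H^{-2}$, $u\mapsto u(0)$, is injective. By the Lusin--Souslin theorem, $\mathcal G:={\rm ev}_0(\mathcal S)$ is a Borel set and ${\rm ev}_0^{-1}$ is a Borel map. By Lemma~\ref{Lem:lagrange}, $\mathcal G\subseteq C(\T)$. Put $\Phi_t(u_0):=({\rm ev}_0^{-1}u_0)(t)$. As $\mathcal S$ is invariant under translations in time, $(\Phi_t)$ is a group of Borel bijections of $\mathcal G$.

By Lemma~\ref{Lem:galerkin}, the sequence $u^N$ satisfies the assumptions of Proposition~\ref{Prop:limit}. The theorems of Prokhorov and Skorokhod then provide a random element $u$ of $\mathcal S$ such that every $u(t)$ has law $\gamma$. Hence $\gamma(\mathcal G)=1$. Since $u(t)=\Phi_t(u(0))$, the maps $\Phi_t$ preserve $\gamma$. This proves $(i)$ and $(ii)$.

For $(iii)$, note that the constant sequence $\tilde u^N:=\Phi_\cdot(u_0)$ also satisfies the assumptions of Proposition~\ref{Prop:limit}. So any subsequence of the pairs $(u^N,\tilde u^N)$ has a further subsequence which, after a change of probability space, converges almost surely to a pair $(u,\tilde u)$ of elements of $\mathcal S$, and along which the flows converge as well. From $u^N(0)=P_N\tilde u^N(0)$ we get $u(0)=\tilde u(0)$, and hence $u=\tilde u$. Thus the distance between $u^N$ and $\tilde u^N$, and that between their flows, tend to $0$ in law, and therefore in probability. \finishproof

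\begin{Rem}
If $u$ is a solution, then so is $\lambda u(\lambda t)$. Hence $\mathcal G$ is invariant under multiplication by real numbers, $\varphi(t;u_0)={\rm Exp}(tu_0)$, and Theorem~\ref{Th:main} holds for the Gibbs measure at any temperature. By the Cameron--Martin theorem, for every velocity $v\in H^{3/2}$ and every $\varepsilon>0$, the datum $v+\varepsilon u_0$ lies in $\mathcal G$ for $\gamma$-almost every $u_0$.
\end{Rem}

\section{Metrics of order $s\ne3/2$}\label{Sec:other}
In this section $s\ge1$ and $Z=\emptyset$. In the variables $\eta_n:=a(n)^{1/2}\widehat{u^N}(n)$, $|n|\le N$, the system \eqref{e:galerkin} reads
\[
\dot\eta_n=\sum_{p+q=n}c(p,q)\,\eta_p\eta_q,\qquad c(p,q):=-\frac\ii2\,\frac{(q+2p)a(q)+(p+2q)a(p)}{\sqrt{a(p)a(q)a(p+q)}} .
\]
By Lemma~\ref{Lem:galerkin}, at each time the $\eta_n$ are distributed as in \eqref{e:gibbs}.

\begin{Lemma}\label{Lem:c}
Let $\kappa:=-\frac\ii2(3-2s)a(1)^{-1/2}$. Then, uniformly in $p,q,r\in\Z$,
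\[
c(1-r,r)=\kappa+O(\langle r\rangle^{-1}),\qquad c(p,q)=-\tfrac\ii2(p+q)\big(a(p)^{-1/2}+a(q)^{-1/2}\big)+O(1).
\]
\end{Lemma}
{\it Proof.} By \eqref{e:symbol}, $\theta:=\sqrt{a(r-1)/a(r)}=1-s/r+O(r^{-2})$. The first formula follows, since $(r+1)\theta+(2-r)\theta^{-1}=3-2s+O(1/r)$.

For the second, assume by symmetry that $|p|\le|q|$, and put $n:=p+q$. We may assume that $|q|$ is large. If $|n|\le|q|/8$, the numerator of $c$ is $O(|n||q|^{2s})$, so $c=O(\langle n\rangle^{1-s})$, and the stated main term is bounded too. If $|p|\le|q|/8$, then
\[
(q+2p)\sqrt{a(q)/a(n)}=n+O(|p|).
\]
The other term of $c$ is $O(\langle p\rangle^s|q|^{1-2s})$, and $|p|a(p)^{-1/2}$ and $na(q)^{-1/2}$ are bounded. In the remaining case $|p|,|q|,|n|$ are comparable, and all terms are $O(|q|^{1-s})$. \finishproof

{\it Proof of Theorem~\ref{Th:other}.} Since $\kappa\ne0$, Wick's formula and Lemma~\ref{Lem:c} give, for large $N$,
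\begin{equation}\label{e:first}
\E|\dot\eta_1|^2=2\sum_{r=1-N}^N|c(1-r,r)|^2\ge cN .
\end{equation}
Differentiating once more,
\[
\ddot\eta_1=\sum2\,c(1-r,r)\,c(p,q)\,\eta_p\eta_q\eta_r,
\]
where the sum is over $p+q+r=1$ with $|p|,|q|,|r|\le N$ and $r\ne-N$. By Lemma~\ref{Lem:c}, the coefficient is
\[
\ii\kappa\,r\big(a(p)^{-1/2}+a(q)^{-1/2}\big)+O(1).
\]
Let $b(p,q,r)$ be the symmetrization of the coefficient. If none of $p,q,r$ equals $-N$, the symmetrization of the main term is $\frac{\ii\kappa}3\sum_{m\in\{p,q,r\}}(1-m)a(m)^{-1/2}$, counted with multiplicity. This is bounded because $s\ge1$, so $b=O(1)$. If one of the indices equals $-N$, then
\[
|b|\le C+CN\big(a(p)^{-1/2}+a(q)^{-1/2}+a(r)^{-1/2}\big).
\]
As $\sum1/a(n)<\infty$ and $N/a(N)\le C$, Wick's formula gives
\begin{equation}\label{e:second}
\E|\ddot\eta_1|^2=6\sum|b(p,q,r)|^2+9\Big|\sum_pb(p,-p,1)\Big|^2\le CN^2 .
\end{equation}
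By Taylor's formula, stationarity, \eqref{e:first} and \eqref{e:second},
\[
\big(\E|\eta_1(t)-\eta_1(0)|^2\big)^{1/2}\ge ct\sqrt N-Ct^2N .
\]
For $t_N:=\varepsilon N^{-1/2}$ with a small fixed $\varepsilon$, the right hand side is a positive constant. The fourth moments of $\eta_1(t)$ do not depend on $t$ or $N$. By the Paley--Zygmund inequality there is $\delta>0$ such that $|\eta_1(t_N)-\eta_1(0)|>\delta$ with probability at least $\delta$, for all large $N$. As $t_N\to0$, no subsequence is tight in $C([0,1],\C)$. \finishproof

\section{The large genus limit}\label{Sec:genus}
In this section $a(n)=|n|^3-|n|$. For symmetric $2$-tensors on an oriented surface with metric $g$ put
\[
(h,k):={\rm tr}(g^{-1}hg^{-1}k),\qquad\langle h,k\rangle:=\frac1{8\pi}\int(h,k)\,dA .
\]
A product of three trace-free symmetric $2\times2$ matrices has trace zero. So if $g,h,k$ depend on a parameter and $\dot g,h,k$ are trace-free, then
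\begin{equation}\label{e:leibniz}
(h,k)^\cdot=(\dot h,k)+(h,\dot k),\qquad(dA)^\cdot=0 .
\end{equation}
We call $h$ a {\em TT tensor} if it is the real part of a holomorphic quadratic differential. We will use the following known facts about a closed oriented surface $\Sigma$ of genus $\gs\ge2$.
\begin{itemize}
\item[(A)] In the space of hyperbolic metrics on $\Sigma$, the TT tensors form the orthogonal complement, of dimension $6\gs-6$, of the orbits of the diffeomorphism group. The metric which $\langle\cdot,\cdot\rangle$ induces on Teichm\"uller space is the Weil--Petersson metric, up to a constant factor \cite{Tro}. We use this normalization.
\item[(B)] Moduli space has finite Weil--Petersson volume, and almost every geodesic is defined for all times. The geodesic flow preserves the Liouville measure (\cite{Wol}; see also \cite[Introduction]{BMW}).
\item[(C)] Choose a surface according to the normalized Weil--Petersson volume, and a point on it according to the normalized area. As $\gs\to\infty$, the injectivity radius at this point tends to infinity in probability (\cite[\S4.4]{Mir}, \cite[Theorem 2]{Mon}).
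\end{itemize}

\medskip

{\it Vector fields on the disc:} Let $\DD$ be the unit disc with the metric $g_\DD=4\tau^{-2}|dz|^2$, where $\tau:=1-|z|^2$. To a velocity $u$ we associate
\[
f_u:=\ii\sum_{n\ge2}\hat u(n)z^{n+1},\qquad q_u:=-4f_u''',\qquad h_u:=\re(q_u\,dz^2),
\]
and the vector field, written as a complex function,
\[
Y_u:=f_u+\ii\sum_{n\ge2}\overline{\hat u(n)}\,\bar z^{n-1}\Big(1+(n-1)\tau+\tfrac12n(n-1)\tau^2\Big).
\]
This is the extension of $u$ by a harmonic Beltrami differential, cf. \cite{Ahl}. Differentiating term by term, one finds
\begin{equation}\label{e:Y}
\bar\p Y_u=\tfrac18\tau^2\bar q_u,\qquad\tau\re\p Y_u+2\re(\bar zY_u)=0,\qquad Y_u(0)=\p Y_u(0)=0 .
\end{equation}
The second identity says that $Y_u$ is divergence free. For any vector field $W$, the trace-free part of the Lie derivative $\Lc_Wg_\DD$ is $8\tau^{-2}\re(\overline{\bar\p W}\,dz^2)$. Hence $\Lc_{Y_u}g_\DD=h_u$. Moreover,
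\begin{equation}\label{e:pointwise}
(h_u,h_w)=\tfrac18\tau^4\re(q_u\bar q_w).
\end{equation}
Since $\int_\DD|z|^{2n-4}\tau^2\,d^2z=2\pi/a(n)$, it follows that $\langle h_u,h_w\rangle=\langle u,w\rangle_A$ if $w$ is a trigonometric polynomial and $h_u$ is bounded.

Every bounded TT tensor on $\DD$ equals $h_u$ for a unique velocity $u$. Indeed, boundedness means that $f_u'''=O(\tau^{-2})$. Integrating, we get $f_u''=O(\tau^{-1})$, $f_u'=O(\log(2/\tau))$ and $f_u=O(1)$. In particular $u$ lies in the Zygmund class, and so in $X$. Writing $Y_u$ in terms of $f_u,f_u',f_u''$, we also get
\begin{equation}\label{e:Ybounds}
|Y_u|+|\bar\p Y_u|\le C,\qquad|\p Y_u|\le C\log(2/\tau).
\end{equation}
All these bounds depend only on $\sup|h_u|$. So $Y_u$ is log-Lipschitz on the closed disc. On the boundary it equals $\ii zu$, which is the vector field $u\,\p_x$.

\begin{Lemma}\label{Lem:disc}
Let $h_u$ be bounded, and let $w$ be a trigonometric polynomial with $\hat w|_Z=0$. Then
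\[
\lim_{r\to1}\frac1{8\pi}\int_{|z|<r}(\Lc_{Y_u}h_u,h_w)\,dA=-\langle B(u,u),w\rangle_A .
\]
\end{Lemma}
{\it Proof.} Let $Y=Y_v$ with $h_v$ bounded. By \eqref{e:leibniz},
\[
Y(h_u,h_w)=(\Lc_Yh_u,h_w)+(h_u,\Lc_Yh_w).
\]
We integrate this over $|z|<r$. Since $Y$ is divergence free, the left hand side gives a boundary term. It tends to $0$ as $r\to1$, because $(h_u,h_w)=O(\tau^2)$ and, by \eqref{e:Y} and \eqref{e:Ybounds}, $\re(\bar zY)=O(\tau\log(2/\tau))$. Further,
\begin{equation}\label{e:dominated}
(h_u,\Lc_Yh_w)\,dA=\tfrac12\tau^2\re\big(\bar q_u(Yq_w'+2q_w\p Y)\big)\,d^2z=O(\log(2/\tau))\,d^2z
\end{equation}
is integrable. Hence
\begin{equation}\label{e:skew}
\lim_{r\to1}\frac1{8\pi}\int_{|z|<r}(\Lc_Yh_u,h_w)\,dA=-\langle h_u,\Lc_Yh_w\rangle,
\end{equation}
and it remains to show that $\langle h_u,\Lc_{Y_u}h_w\rangle=\langle B(u,u),w\rangle_A$.

First let $u$ be a trigonometric polynomial, and put $W:=[Y_u,Y_w]$. Then
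\[
\Lc_{Y_u}h_w=\Lc_{Y_u}\Lc_{Y_w}g_\DD=\Lc_Wg_\DD+\Lc_{Y_w}h_u .
\]
By \eqref{e:skew}, applied to the field $Y_w$ and the pair $h_u,h_u$, we have $\langle h_u,\Lc_{Y_w}h_u\rangle=0$. The field $W$ is smooth on the closed disc and equals $\ii z[u,w]$ on the boundary. Also $\ii z^2q_u=4\sum_{n\ge2}a(n)\hat u(n)z^n$. So Stokes' theorem gives
\[
\langle h_u,\Lc_Wg_\DD\rangle=\frac1{2\pi}\re\int_\DD q_u\,\bar\p W\,d^2z=\frac1{4\pi}\re\int_\T\ii z^2q_u\,[u,w]\,dx=\langle u,[u,w]\rangle_A .
\]
By \eqref{e:arnold} this is the required identity.

For general $u$ we apply it to the Fej\'er means of $u$. These are averages of rotations of $u$, so their tensors are uniformly bounded. The left hand side converges by \eqref{e:dominated} and dominated convergence. The right hand side converges by \eqref{e:Bbound}. \finishproof

{\it The process $u^\gs$:} By (A), a Weil--Petersson geodesic lifts to a smooth curve of hyperbolic metrics $g_t$ on $\Sigma$ such that $\dot g_t$ is a TT tensor for $g_t$. Fix a $g_0$-unit tangent vector $e_0$ at a point $p\in\Sigma$, and let $e_t\in T_p\Sigma$ solve $\dot e=-\frac12g^{-1}\dot g\,e$. Then $e_t$ is a $g_t$-unit vector.

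Let $\pi_t:\DD\to(\Sigma,g_t)$ be the orientation preserving, locally isometric covering which sends the unit vector $e_*=\frac12$ at $0$ to $e_t$. Let $\Gamma_t$ be its deck group. The tensor $\pi_t^*\dot g_t$ is bounded, locally uniformly in $t$. Define $u(t)$ by
\[
h_{u(t)}=\pi_t^*\dot g_t .
\]
Let $\Psi_t$ be the smooth family of diffeomorphisms of $\DD$ with $\Psi_0=\id$ and $\pi_t\circ\Psi_t=\pi_0$. It conjugates $\Gamma_0$ to $\Gamma_t$.

\begin{Prop}\label{Prop:wp}
The curve $u$ is a solution of \eqref{e:euler}, and its flow is the boundary value of $\Psi_t$.
\end{Prop}
{\it Proof.} Let $Y:=\dot\Psi\circ\Psi^{-1}$. For any family of tensors $k_t$ on $\Sigma$,
\begin{equation}\label{e:pull}
\pi_t^*\dot k_t=\p_t(\pi_t^*k_t)+\Lc_Y\pi_t^*k_t .
\end{equation}
For $k=g$ this gives $\Lc_Yg_\DD=h_u$, so $Y-Y_u$ is a Killing field. As $\pi_t(0)=p$, we have $Y(0)=0$. Differentiating $d\pi_t(e_*)=e_t$ gives $dY(0)e_*=\frac12g_\DD^{-1}h_ue_*$. Since $\frac12g_\DD^{-1}h_u$ is the symmetric part of $dY(0)$, the antisymmetric part vanishes. By \eqref{e:Y} the same is true for $Y_u$, and so $Y=Y_u$. This field is log-Lipschitz on the closed disc. Hence $\Psi_t$ extends continuously to the boundary, where it is the flow of $u$.

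Next we claim that $\langle\ddot g_t,k\rangle=0$ for every TT tensor $k$ of $g_t$. Let $k_t$ be a smooth family of TT tensors of $g_t$, compactly supported in $t$. Vary $g_t$ through hyperbolic metrics in the direction $k_t$. By (A), the energy of the varied curve is at least that of its projection to Teichm\"uller space, with equality for the original curve. The projection of the original curve is a geodesic, so the first variation $\int\langle\dot g,\dot k\rangle\,dt$ of the energy vanishes. Here, and in the integration by parts which now yields $\int\langle\ddot g,k\rangle\,dt=0$, we use \eqref{e:leibniz}. The claim follows.

Let $w$ be a trigonometric polynomial with $\hat w|_Z=0$. Since $|h_w|=O(\tau^2)$ is integrable on $\DD$, the Poincar\'e series $\Theta h_w:=\sum_{\sigma\in\Gamma_t}\sigma^*h_w$ defines a TT tensor on $(\Sigma,g_t)$, and
\begin{equation}\label{e:unfold}
\langle k,\Theta h_w\rangle_\Sigma=\langle\pi_t^*k,h_w\rangle_\DD
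\end{equation}
for every continuous symmetric tensor $k$ on $\Sigma$. Take $k=\ddot g_t$ and use \eqref{e:pull} for $\dot g$. By the claim and Lemma~\ref{Lem:disc},
\[
0=\lim_{r\to1}\frac1{8\pi}\int_{|z|<r}(\p_th_u+\Lc_{Y_u}h_u,h_w)\,dA=\frac d{dt}\langle u,w\rangle_A-\langle B(u,u),w\rangle_A .
\]
For the first term we used that only finitely many Taylor coefficients of $q_u$ contribute to the integral. As $\|u(t)\|_X$ is locally bounded, $u$ is a solution. \finishproof

Now choose $g_0$ according to the normalized Weil--Petersson volume of moduli space. Given $g_0$, choose $\dot g_0$ as a standard Gaussian in the Euclidean space of TT tensors, and independently choose $e_0$ uniformly in the unit tangent bundle of $(\Sigma,g_0)$. By (B) the geodesic is almost surely defined on $\R$. We denote by $u^\gs$ the resulting solution and by $\varphi^\gs$ its flow.

\medskip

{\it Proof of Theorem~\ref{Th:genus}.} We verify the assumptions of Proposition~\ref{Prop:limit}. Assumption (a) holds by Proposition~\ref{Prop:wp}.

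The law of $(g_0,\dot g_0)$ on the tangent bundle of moduli space is the Liouville measure multiplied by a function of the energy. By (B) it is invariant under the geodesic flow. The map $e_0\mapsto e_t$ preserves the uniform measures on the unit tangent bundles, because the area form is constant in $t$ and the map is a linear isometry on each tangent plane. Hence the law of $u^\gs(t)$ does not depend on $t$.

Write $u:=u^\gs(0)$. For fixed $z\in\DD$, the point $\pi_0(z)$ is uniformly distributed on $(\Sigma,g_0)$, since the geodesic flow of this surface and the rotations of its tangent planes preserve the uniform measure. The area of $\Sigma$ is $4\pi(\gs-1)$, and $\E\langle\dot g_0,\dot g_0\rangle=6\gs-6$. So
\[
\E\,(h_u,h_u)(z)=\frac{8\pi(6\gs-6)}{4\pi(\gs-1)}=12 .
\]
By \eqref{e:pointwise}, $\E|q_u(z)|^2=96\,\tau^{-4}$. Averaging over $\arg z$, we obtain
\[
16\sum_{n\ge2}a(n)^2\,\E|\hat u(n)|^2\,|z|^{2n-4}=96\,\tau^{-4}=16\sum_{n\ge2}a(n)|z|^{2n-4}.
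\]
Thus $\E|\hat u(n)|^2=\alpha(n)$ in every genus, and (b) holds.

Let $w$ be a trigonometric polynomial with $\hat w|_Z=0$. By \eqref{e:unfold}, $\langle u,w\rangle_A=\langle\dot g_0,\Theta h_w\rangle_\Sigma$. Given $g_0$ and $e_0$, this is a centered Gaussian of variance
\[
\langle\Theta h_w,\Theta h_w\rangle_\Sigma=\|w\|_A^2+\sum_{\sigma\in\Gamma_0\setminus\{\id\}}\langle\sigma^*h_w,h_w\rangle_\DD .
\]
Each term of the sum is a fixed real linear function of finitely many Taylor coefficients at $0$ of $q_w(\sigma z)\sigma'(z)^2$. Since $|\sigma'(z)|\le4\tau(\sigma(0))$ for $|z|\le1/2$, it is at most $C_w\tau(\sigma(0))^2$ in absolute value.

Suppose that the injectivity radius at $p$ is $R\ge1$. Then the hyperbolic unit balls about the points $\sigma(0)$, $\sigma\ne\id$, are disjoint and lie outside the hyperbolic ball $\mathcal B_R$ of radius $R$ about $0$. On each of them $\tau$ varies by a bounded factor. So the sum is at most
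\[
C_w\int_{\DD\setminus\mathcal B_R}\tau^2\,dA,
\]
which tends to $0$ as $R\to\infty$. By (C), the conditional variance tends to $\|w\|_A^2$ in probability. Hence $\langle u,w\rangle_A$ converges in law to a centered Gaussian of variance $\|w\|_A^2$, which is its law under $\gamma$. This proves (c).

By Proposition~\ref{Prop:limit} and Skorokhod's theorem, every subsequence of $(u^\gs,\varphi^\gs)$ has a further subsequence converging in law to a pair consisting of a solution on $\R$, whose initial value has law $\gamma$, and of its flow. By Theorem~\ref{Th:main} this pair has the law of $\big(\Phi_\cdot(u_0),\varphi(\cdot\,;u_0)\big)$. Hence the whole sequence converges. \finishproof

\appendix
\section{Bilinear multipliers}\label{App}
For $m\in C_c^\infty(\R^2)$ let $G(u,v):=\sum_{p,q}m(p,q)\hat u(p)\hat v(q)e^{\ii(p+q)x}$, and let $\Cc_G$ be as in section~\ref{Sec:F}.

\begin{Lemma}\label{Lem:kernel}
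Let $\lambda_1,\lambda_2,M>0$. Let $m_0\in C_c^\infty(\R^2)$ be supported in $[-\lambda_1,\lambda_1]\times[-\lambda_2,\lambda_2]$ and satisfy $|\p_1^\mu\p_2^\nu m_0|\le M\lambda_1^{-\mu}\lambda_2^{-\nu}$ for $\mu+\nu\le6$. If $m(p,q)=m_0(p,q)$ or $m(p,q)=m_0(p+q,q)$, then \eqref{e:pieces} holds with an absolute constant $C$.
\end{Lemma}
{\it Proof.} Let $k_0$ be the inverse Fourier transform of $m_0$ on $\R^2$. Rescaling to $\lambda_1=\lambda_2=1$ and integrating by parts shows that
\begin{equation}\label{e:kernel}
\iint\big(|k_0|+|y\,\p_1k_0|+|z\,\p_2k_0|\big)(y,z)\,dy\,dz\le CM .
\end{equation}
We have
\[
G(u,v)(x)=\iint k(y,z)\,u(x-y)\,v(x-z)\,dy\,dz,
\]
with $k(y,z)=k_0(y,z)$ in the first case and $k(y,z)=k_0(y,z-y)$ in the second. This gives the bound for $G$.

Fix $x$, and put $\zeta_1:=\zeta(x)-\zeta(x-y)$ and $\zeta_2:=\zeta(x)-\zeta(x-z)$. Then
\begin{align*}
\Cc_G(\zeta;u,v)(x)&=\iint k\,\big[\zeta_1u'(x-y)v(x-z)+\zeta_2u(x-y)v'(x-z)\big]\,dy\,dz\\
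&=\iint\big[\p_y(k\zeta_1)+\p_z(k\zeta_2)\big]\,u(x-y)\,v(x-z)\,dy\,dz .
\end{align*}
The terms in which $\zeta_1$ or $\zeta_2$ is differentiated are bounded by $2\|\zeta'\|_\infty|k|$. In the first case the others are bounded by $\|\zeta'\|_\infty(|y\,\p_1k_0|+|z\,\p_2k_0|)$. In the second case they equal
\[
\zeta_1\,\p_1k_0(y,z-y)+(\zeta_2-\zeta_1)\,\p_2k_0(y,z-y),
\]
where $|\zeta_1|\le\|\zeta'\|_\infty|y|$ and $|\zeta_2-\zeta_1|\le\|\zeta'\|_\infty|z-y|$. In both cases \eqref{e:kernel} gives the result. \finishproof

\end{document}
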